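\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Z}{\mathbb Z}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\sm}{\setminus}
\newcommand{\cS}{\mathcal S}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\begin{document}
\begin{center}\LARGE Totally Unimodular Linear Programs\\ in Polylogarithmic Parallel Time\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that linear programming with a totally unimodular matrix and unary data reduces in NC to minimum weight bipartite perfect matching. So it lies in RNC and in quasi-NC. The proof computes Seymour's decomposition in parallel, summarizes each part by a table, and replaces each table by a flow network.

The same tools show that total unimodularity can be tested in NC, and that the independence polytope of a regular matroid with $n$ elements and rank $r$ has an extended formulation of size $O(rn)$. The previous bound was $O(n^6)$.
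\end{abstract}

\section{Introduction}
Linear programming is P-complete, so it is not expected to be solvable in polylogarithmic time on polynomially many processors. Bipartite matching and network flow with small numbers are solvable in this way with randomization \cite{KUW,MVV}. Their constraint matrices are {\em totally unimodular}: all subdeterminants lie in $\{0,\pm1\}$. Does that property alone give a fast parallel algorithm?

Gurjar, Thierauf, and Vishnoi \cite{GTV} extended one half of the matching algorithm, the derandomized isolation of a vertex, to totally unimodular $0/1$ polytopes. The other half is a determinant that lists the vertices, and none is known in that generality. To our knowledge the best parallel time so far is that of interior point methods, roughly the square root of the dimension \cite{LS}. We answer the question affirmatively.

\begin{theorem}\label{main}
Let $A$ be totally unimodular and let $b,c$ be integer vectors given in unary. The program $\min\{cx:Ax\le b\}$ can be solved by an NC algorithm that makes logarithmically many rounds of calls for a minimum weight perfect matching in a bipartite graph with unary weights. Hence it can be solved in RNC and in quasi-NC.
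\end{theorem}

To solve means to return an integer optimal solution, or to report infeasibility or unboundedness. The last sentence follows from \cite{MVV} and \cite{FGT}. An NC algorithm for finding such matchings makes the whole algorithm NC. Such an algorithm for bipartite matching has been announced in \cite{CGGRT}; our proofs do not use it. Neither $b$ nor $c$ can be allowed in binary unless all of P is in RNC, because maximum flow, and so also its dual, is P-complete \cite{GSS}.

The proof gives a parallel version of the recognition algorithms of \cite{Sey,Tru}.

\begin{theorem}\label{recog}
Total unimodularity can be tested in NC.
\end{theorem}

The method also has a polyhedral side. The {\em independence polytope} of a matroid is the convex hull of the characteristic vectors of its independent sets. The {\em size} of an extended formulation is its number of inequalities. For graphic matroids with $n$ elements and rank $r$, size $O(rn)$ suffices \cite{Mar}. For regular matroids, bounds of $O(n^2)$ and $O(rn)$ were claimed and then withdrawn, after which Aprile and Fiorini proved $O(n^6)$; see \cite{AF} for this history. Hertrich, Kober, and Loho \cite{HKL} reach $O(n^3)$ with a difference of two formulations.

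\begin{theorem}\label{compact}
The independence polytope of a regular matroid with $n$ elements and rank $r\ge1$ has an extended formulation of size $O(rn)$.
\end{theorem}

For complete graphs this is $O(r^3)$, so the near-cubic lower bound of \cite{Cubic} leaves little room for improvement.

\medskip
Our starting point is the master/servant decomposition that Conforti, Gerards, and Pashkovich \cite{CGP} developed for stable sets. A part that is cut off, the servant, must be solved once for every state of the cut. Treating these problems separately multiplies the work at every level. They avoid this by decomposing the servant only once, as a rooted object, and by handing its table of optimal values to the master, where added nodes ``linearize'' it. We apply this scheme to the following theorem.

\begin{theorem}[Seymour \cite{Sey}]\label{seymour}
A $3$-connected regular matroid that has no $3$-separation with at least four elements on each side is graphic, cographic, or the rank $5$ matroid $R_{10}$.
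\end{theorem}

Sequential algorithms have used this decomposition before, for instance \cite{AWZ}. A parallel algorithm meets two further obstacles. It must split off many parts at once, although their separations may cross. It must also turn the two-dimensional table of an arbitrary servant into a network.

\head{Notation.}
Matroid terminology follows \cite{Oxl}. The span of a set $X$ of vectors is $\spn X$, and $r(X)$ is its dimension. A {\em system} is a finite set $E$ of nonzero rational vectors, with $a$ and $-a$ identified, all of whose bases generate the same lattice. Equivalently, the matrix of coordinates of $E$ with respect to a basis $B\subseteq E$ is totally unimodular. Subsets of systems are systems, and the matroids of systems are the simple regular matroids. By Camion's theorem, two totally unimodular matrices with the same support differ by sign changes of rows and columns \cite{Oxl}. A {\em point} of $E$ is a linear function on $\spn E$ that is integer on $E$.

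For $X\subseteq E$, let $\lambda(X)=r(X)+r(E\sm X)-r(E)$. This is the dimension of $\spn X\cap\spn{E\sm X}$, and it is submodular. We call $(X,E\sm X)$ a {\em separation of order $\lambda(X)$} if neither side spans $\spn E$.

We use freely that linear algebra, reachability, topological sorting, shortest paths with unary lengths, and maximal stable sets in graphs are in NC \cite{KR}.

\section{Solving totally unimodular programs by decomposition}
A {\em frame} of rank $0$, $1$, or $2$ is, respectively, the empty set, a single vector, or three vectors that span a plane and are signed to have sum zero. Frames are the cutsets of our decomposition.

\begin{fact}\label{trace}
If $T$ is a frame in a system $E$ and $X\subseteq E$, then $\spn X\cap\spn T$ is spanned by a subset of $T$.
\end{fact}
\begin{proof}
Otherwise $T$ has three vectors, and they are nonzero and parallel modulo $\spn X$. Adding any one of them to a fixed basis of $X$ gives bases of one subspace, and hence of one lattice. So they are equal up to sign modulo $\spn X$, and their sum is not zero.
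\end{proof}

\begin{fact}\label{glue}
If systems $E_1,E_2$ both contain a frame $T$ with $\spn{E_1}\cap\spn{E_2}=\spn T$, then $E_1\cup E_2$ is a system.
\end{fact}
\begin{proof}
Let $B$ be a basis of the union, $B_1=B\cap E_1$, and $B_2=B\sm B_1$. Each $B_i$ spans $\spn{E_i}$ modulo $\spn T$. Counting dimensions shows that the spaces $\spn{B_i}\cap\spn T$ are complementary in $\spn T$. By Fact~\ref{trace} they have bases $T_i\subseteq T$, and $T_i$ lies in the lattice of $B_i$. Now $B_1\cup T_2$ is a basis of $E_1$ and $B_2\cup T_1$ is a basis of $E_2$. So the lattice of $B$ contains $E_1\cup E_2$.
\end{proof}

\head{Decomposition trees.}
A {\em decomposition tree} of $E$ is a tree whose nodes are systems in $\spn E$, called {\em pieces}, that together contain $E$. Each edge carries a frame contained in both of its ends, and we require
\begin{equation}\label{area}
r(E)=\sum_{\text{pieces }P}r(P)-\sum_{\text{frames }T}r(T).
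\end{equation}
Choose a top piece. The {\em root} of any other piece is the frame on the edge to its parent; the top piece has empty root. The {\em area} of a piece is its rank minus that of its root. So (\ref{area}) says that the areas add up to $r(E)$, as they add up in \cite{CGP}.

Add the pieces one by one, parents first. By (\ref{area}), the span of each piece meets the span of the earlier ones in exactly the span of its root. Hence the union of the pieces is a system, by Fact~\ref{glue}. Its points are the families of points of the pieces that agree on the frames. The same holds for every subtree.

Suppose a piece $P$ has a separation $(X,Y)$, and $T$ is a frame spanning $\spn X\cap\spn Y$ such that $P\cup T$ is a system. Then we can {\em split} $P$ into adjacent pieces $X\cup T$ and $Y\cup T$. Every old frame in $P$ lies in one of these. Indeed, if two vectors of a frame lie in $X$, then the third lies in $X$ or in $\spn T$, and in the latter case it belongs to $T$ by Fact~\ref{trace}. So the old edges can be reattached, and (\ref{area}) is preserved.

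\head{The table of a servant.}
A {\em state} of a frame is one of its points. So for rank $1$ it is an integer, and for rank $2$ it is an integer triple with sum zero. Two states {\em agree in sign} if no coordinate is positive in one and negative in the other. A function $f$ from states to $\Z\cup\{\infty\}$ is {\em convex} if
\begin{equation}\label{convex}
f(z+u)+f(z+v)\le f(z)+f(z+u+v)\quad\text{whenever $u,v$ agree in sign.}
\end{equation}

\begin{lemma}\label{table}
Let $T$ be a frame in a system $E$. For $a\in E$, let $\varphi_a$ be convex on $\Z$ and infinite outside a bounded interval. Then the table
$$f(z)=\min\Big\{\sum_{a\in E}\varphi_a(x(a)):\ x\text{ a point of }E,\ x|_T=z\Big\}$$
is convex.
\end{lemma}
\begin{proof}
Let $x$ and $x+d$ attain $f(z)$ and $f(z+u+v)$. By conformal decomposition in regular spaces \cite{Tut}, $d$ is a sum of $\{0,\pm1\}$-valued points, each having the sign of $d$ wherever it is nonzero. Their restrictions to $T$ decompose $u+v$ in the same way. The nonzero terms of such a decomposition of a state are unique, because at most two nonzero $\{0,\pm1\}$-valued states conform to it and they are linearly independent. Decomposing $u$ and $v$ separately gives one such decomposition. So some of the summands of $d$ add up to a point $d'$ with $d'|_T=u$. The points $x+d'$ and $x+d-d'$ now prove (\ref{convex}), by convexity of each $\varphi_a$.
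\end{proof}

\head{Outline.}
Call a system {\em basic} if it has rank at most $11$ or has no separation of order at most $2$. In Section~\ref{sec:dec} we find a decomposition tree with basic pieces. In Section~\ref{sec:lin} we turn convex tables into networks. Section~\ref{sec:eval} evaluates the tree.

\subsection{Decomposing in parallel---Proof of Theorem~\ref{recog}}\label{sec:dec}
In the next three lemmas, $k\in\{0,1,2\}$ and $E$ is a system of rank $r\ge12$ with no separation of order less than $k$. We fix a basis $B\subseteq E$. Let $D$ be the coordinate matrix, with rows $B$ and columns $N=E\sm B$.

\begin{lemma}\label{frame}
For each separation $(X,Y)$ of order $k$ there is a unique frame $T$ spanning $W=\spn X\cap\spn Y$ such that $E\cup T$ is a system. It can be found in NC.
\end{lemma}
\begin{proof}
Existence is standard. Let $M$ be the matroid of $E$. For $k=1$, it is a $2$-sum of regular matroids. For $k=2$, it is $3$-connected. If both sides have at least four elements, $M$ is a $3$-sum along $(X,Y)$ of two of its minors \cite{Sey}. Otherwise one side is a triad, and the two parts are $M(K_4)$ and the $Y$-$\Delta$ exchange of $M$, which is regular \cite[Section 11.5]{Oxl}. In each case the generalized parallel connection of the parts is a regular extension of $M$, by Fact~\ref{glue}. By Camion's theorem, $E$ extends to a system representing it, up to parallel elements.

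All vectors of $T$ have coordinates in $\{0,\pm1\}$. We list all such vectors of $W$ by trying their values on $k$ suitable coordinates. Up to sign the nonzero ones form $T$, unless $k=2$ and they are $a$, $b$, $a+b$, $a-b$, where $a$ and $b$ have disjoint supports. Then $T$ consists of $a$, $b$, and one of $a\pm b$.

To decide which, take a shortest path between the two supports in the bipartite graph of nonzero entries of $D$. This graph is connected because $M$ is. The rows and columns of the path, together with the column $a\pm b$, form a square matrix whose determinant has exactly two nonzero terms. So one of the two signs gives determinant $\pm2$, and that sign is excluded.
\end{proof}

Let $w(X)=|X\cap B|$. A set $X$ with $\lambda(X)\le k$ is {\em light} if $w(X)<r/3$ and {\em balanced} if $r/3\le w(X)\le 2r/3$. Note that $r(X)\le w(X)+\lambda(X)$. The next proof uses the known method of growing a separation from a small submatrix \cite{Tru}.

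\begin{lemma}\label{list}
In NC we can find a balanced set if there is one. If there is none, we can list light sets such that every light set is contained in a listed one.
\end{lemma}
\begin{proof}
We have
$$\lambda(X)=\operatorname{rank}D[B\cap X,N\sm X]+\operatorname{rank}D[B\sm X,N\cap X].$$
Try all pairs of nonsingular submatrices $D[I,J]$ and $D[I',J']$, possibly empty, with $|I|+|I'|\le k$. They are maximal nonsingular submatrices of these two blocks exactly when $X$ contains $I\cup J'$, avoids $I'\cup J$, and satisfies
\begin{align*}
i\in X\Rightarrow j\in X&\qquad\text{if }\det D[I+i,J+j]\ne0,\\
j\in X\Rightarrow i\in X&\qquad\text{if }\det D[I'+i,J'+j]\ne0.
\end{align*}
So the sets with $\lambda\le k$ form polynomially many lattices, each given by a digraph of implications. In each nonempty lattice, compute a maximal chain by sorting the strong components. For each $e\in E$, also compute the largest member avoiding $e$ and the smallest member containing $e$, if they exist. Suppose that none of these candidates is balanced.

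Consider one lattice. If its largest member is light, or its smallest member has weight above $2r/3$, there is nothing to prove. Otherwise the chain jumps over the balanced range, at a strong component $K$ with $w(K)>r/3$. The largest member avoiding $K$ is a candidate of weight below $2r/3$, so it is light. The smallest member containing $K$ is a candidate of weight above $r/3$, so its weight exceeds $2r/3$. Every member avoids or contains $K$. Hence no member is balanced, and every light member lies in a light candidate.
\end{proof}

When there is no balanced set, we cut off all small sides at once. They can overlap slightly, as they do around the quasi-$4$-connected components of a graph \cite{Gro}.

\begin{lemma}\label{star}
If there is no balanced set, we can find in NC a decomposition tree of $E$ that is a star, whose leaves have rank at most $r/3+2$ and whose center has no separation of order at most $k$.
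\end{lemma}
\begin{proof}
Let $X^\circ=X\sm\spn{E\sm X}$. This operation is monotone and idempotent, and it does not increase $\lambda$. A {\em pocket} is a nonempty light set $X$ with $X^\circ=X$. It is one side of a separation of order $k$, so $r(X)>k$. We obtain the maximal pockets $X_1,X_2,\dots$ by applying ${}^\circ$ to the list of Lemma~\ref{list}.

Suppose distinct maximal pockets $X,X'$ meet. Their union is fixed by ${}^\circ$ and has weight below $2r/3$. It is neither balanced nor a pocket, so $\lambda(X\cup X')>k$. By submodularity, $\lambda(X\cap X')<k$. So the complement of $X\cap X'$ spans, and $r(X\cap X')<k$. Hence $k=2$ and $X\cap X'$ is a single vector $e$. As $X'$ is a pocket, $e\notin\spn{X-e}$.

A maximal pocket $X$ has at most three such shared vectors. To see this, let $x_e$ be the linear function on $\spn X$ that is $1$ on $e$ and $0$ on $X-e$. Suppose a nontrivial combination of $x_e$ and $x_f$ vanishes on $\spn X\cap\spn{E\sm X}$. It then extends to a nonzero function vanishing on $E\sm\{e,f\}$, which gives a separation of order at most $1$. So the functions $x_e$ restrict to pairwise independent states of the frame of $X$. These states are $\{0,\pm1\}$-valued, and there are only three such directions.

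So the intersection graph of the maximal pockets has maximum degree at most $3$. Color it with four colors by removing maximal stable sets. Going through the colors in order, put
$$Y_i=\Big(X_i\sm\bigcup\{Y_j: j\text{ has an earlier color}\}\Big)^\circ.$$
Removing a shared vector from $X_i$ lowers its rank, so it does not increase $\lambda$. Thus the nonempty sets $Y_i$ are disjoint pockets. Moreover,
\begin{equation}\label{maximal}
\text{a pocket in $X_i$ that avoids all $Y_j$ with $j\ne i$ lies in $Y_i$.}
\end{equation}

Let $T_i$ be the frame of $(Y_i,E\sm Y_i)$, for $Y_i\neq\emptyset$. It lies in $\spn{E\sm Y_j}$ for every $j$. So we may apply Lemma~\ref{frame} to these separations one after another, keeping the frames already added. By uniqueness this produces the same frames, so $E\cup\bigcup T_i$ is a system. Our star has leaves $Y_i\cup T_i$ and center
$$E_0=\Big(E\sm\bigcup Y_i\Big)\cup\bigcup T_i.$$
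Removing the leaves one at a time verifies (\ref{area}). As for a single split, every frame in $E$ lies in one of the pieces.

Suppose $(P,Q)$ is a separation of $E_0$ of order at most $k$. Each $T_j$ lies in $\spn P$ or in $\spn Q$; assign $Y_j$ to such a side. Let $P'$ be $P\cap E$ together with the sets assigned to $P$, and let $U_P=\spn{P\cup P'}$. Define $Q'$ and $U_Q$ likewise. By (\ref{area}), $\dim U_P+\dim U_Q\le r+k$, so $\lambda(P')\le k$. We may therefore assume that $P'$ is light. Also
$$U_Q\cap\spn{E_0}=\spn Q\ne\spn{E_0}.$$
So $Z=(P')^\circ$, which contains $E\sm U_Q$, is a pocket. Say $Z\subseteq X_i$.

If $Y_j$ is assigned to $P$, then $U_Q\subseteq\spn{E\sm Y_j}$, so $Y_j\subseteq Z\subseteq X_i$. As $r(Y_j)>k$, this forces $j=i$. By (\ref{maximal}), $Z\subseteq Y_i$. But then $U_Q\supseteq\spn{E\sm Y_i}\supseteq\spn{E_0}$, a contradiction.
\end{proof}

\begin{lemma}\label{tree}
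A decomposition tree with basic pieces can be found in NC.
\end{lemma}
\begin{proof}
In one round we treat all unfinished pieces of rank at least $12$ simultaneously. Start with $k=0$. If there is a balanced set, split along it and stop. Otherwise apply Lemma~\ref{star} and continue with the center and $k+1$, until $k=3$ or the center has rank at most $11$.

A piece of rank $s\ge12$ is thereby replaced by pieces that are basic or have rank at most $2s/3+2\le5s/6$. So $O(\log r(E))$ rounds suffice. By (\ref{area}), each round treats at most $r(E)$ pieces, and each of these produces $O(r(E))$ new ones. So the tree has polynomial size.
\end{proof}

\begin{lemma}\label{basic}
For a basic system $E$ of rank at least $12$, we can find in NC an oriented $3$-connected graph $G$ with edge set $E$ such that one of the following holds.
\begin{enumerate}
\item[(a)] The points of $E$ are the differences of integer node potentials, and every frame of rank $2$ in $E$ is a triangle.
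\item[(b)] The points of $E$ are the integer circulations, and every frame of rank $2$ in $E$ is the set of edges at a node of degree $3$.
\end{enumerate}
\end{lemma}
\begin{proof}
In a system, two vectors have rank $2$ and four vectors have rank at least $3$. So the matroid $M$ of $E$ satisfies the hypothesis of Theorem~\ref{seymour}. Hence $M$ or $M^*$ is the cycle matroid of a $3$-connected graph $G$.

In the second case a frame of rank $2$ is a cut with three edges. A shore with $s\ge2$ nodes induces at least $(3s-3)/2>s-1$ edges, so it contains a cycle. If both shores do, the edges inside one shore are one side of a separation of order at most $2$. So one shore is a single node.

We find $G$ by Tutte's method of bridges, trying both $M$ and $M^*$. Say $M=M(G)$, and let $B$ be a basis. For all $b\in B$ in parallel, take the fundamental cocircuit $C$ of $b$. Its {\em bridges} are the components of $M\backslash C$, that is, the blocks of its two shores. A bridge $H$ partitions $C$ into the parallel classes it has in $M/(E\sm(C\cup H))$. Two bridges {\em overlap} unless a class of one and a class of the other together cover $C$. Bridges in the same shore do not overlap. Since $M$ is $3$-connected, the overlap graph is connected \cite{BC}. So its unique bipartition tells how $b$ splits $B-b$.

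These splits determine the tree $B$: two of its edges meet exactly when no third edge separates them, and the splits tell at which ends. The fundamental circuits give the ends of the other edges. By Camion's theorem, the right orientation is a solution of a linear system over GF(2). We check the result against the coordinate matrix of $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{recog}]
A $\{0,\pm1\}$-matrix is totally unimodular exactly when its nonzero rows and the unit vectors form a system. Run the algorithms of Lemmas~\ref{tree} and~\ref{basic} within their resource bounds, and check that the output is a decomposition tree. Pieces of rank at most $11$ are checked by computing all minors, and the others by comparison with their graphs. A totally unimodular input passes. By Fact~\ref{glue}, no other input does.
\end{proof}

\subsection{Linearizing a table}\label{sec:lin}
All networks below have unit arc capacities, integer costs, and integer supplies and demands. A finite convex function $f$ of one variable, restricted to $[-\rho,\rho]$, is modeled by $2\rho$ parallel arcs whose costs are its increments: sending $z+\rho$ units costs $f(z)-f(-\rho)$.

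For frames of rank $2$, finite convex functions are, up to sign, the hives of Knutson and Tao \cite{KT}. We model them by a triangular grid. Such grids are familiar from total positivity and its tropical version \cite{DKK}.

\begin{lemma}\label{gadget}
Let $f$ be a finite convex function on the states of a frame of rank $2$, and let $\rho\ge1$ be an integer. There is an acyclic network with $O(\rho^2)$ arcs, total supply $3\rho$, and sinks $v_1,v_2,v_3$, with the following property. For every state $z$ with all $z_i\ge-\rho$, the cheapest flow that delivers $z_i+\rho$ units to each $v_i$ costs $f(z)$ minus a constant. Each arc cost is a signed sum of at most four values of $f$.
\end{lemma}
\begin{proof}
Let $p=3\rho$ and $g(c,k)=f(c-k-\rho,\ p-c-\rho,\ k-\rho)$. Define
\begin{gather*}
\alpha_k(c)=g(c,k)-g(c-1,k-1),\qquad \beta_k(c)=g(c,k)-g(c,k-1),\\
\delta_k(c)=\alpha_{k+1}(c)-\alpha_k(c)=\beta_{k+1}(c)-\beta_k(c-1).
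\end{gather*}
By (\ref{convex}), $g$ is convex in $c$, $\alpha_k$ is nondecreasing, $\beta_k$ is nonincreasing, and $\delta_k\ge0$.

The network has nodes $q_1,\dots,q_p$ with supply $1$, and grid nodes $(c,k)$ for $1\le k\le c\le p$. We call $c$ the column and $k$ the row. Each grid node has capacity $1$, enforced by splitting it in two. The arcs are:
\begin{center}
\begin{tabular}{ll}
arc & cost\\\hline
$q_c\to v_1$ & $g(c,0)-g(c-1,0)$\\
$q_c\to v_2$ & $0$\\
$q_c\to(c,1)$ & $\alpha_1(c)$\\
$(c,k)\to(c,k+1)$, for $c>k$ & $\delta_k(c)$\\
$(c,k)\to(c-1,k)$, for $c>k$ & $0$\\
$(k,k)\to v_3$ & $0$
\end{tabular}
\end{center}
Suppose $v_1$ is to receive $i$ units and $v_3$ is to receive $h$ units. We claim that the minimum cost is $g(i+h,h)-g(0,0)$.

To attain it, send $q_1,\dots,q_i$ to $v_1$. For $j=1,\dots,h$, send $q_{i+j}$ up its column to row $j$ and then along that row. Send the rest to $v_2$. The paths are disjoint and the $j$th costs $\alpha_j(i+j)$, so the costs telescope to the claimed value.

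For the lower bound, put $\mu_k=\min\{g(c,k):k\le c\le p\}$. Adding $\theta c$ to $g$ adds $\theta(i+h)$ to the cost of every flow under consideration and preserves the properties listed above. So by convexity we may assume $g(i+h,h)=\mu_h$.

Take an integer flow. For $k=1,2,\dots$, reroute the path that enters row $k$ in the lowest column so that it follows this row to $(k,k)$. No other path can use that part of the row. The cost does not increase, since $\delta\ge0$. So we may assume that if paths enter row $k$ in columns $a_1<\dots<a_l$, then they enter row $k+1$ in columns $b_2,\dots,b_l$ with $a_{j-1}<b_j\le a_j$.

Let $\varepsilon_k=\max(\alpha_k,\beta_k)$. By convexity of $g(\cdot,0)$, the numbers $\min\{0,g(c,0)-g(c-1,0)\}$ add up to $\mu_0-g(0,0)$. The arcs from $q_c$ to $v_1$ and $v_2$ cost at least the $c$th of these numbers. The arc from $q_c$ into the grid costs that number plus $\varepsilon_1(c)$. So it suffices to prove, for $k=1,\dots,h$, that
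\begin{equation}\label{row}
\sum_{j=1}^l\varepsilon_k(a_j)+\sum_{j=2}^l\delta_k(b_j)\ \ge\ \sum_{j=2}^l\varepsilon_{k+1}(b_j)+\mu_k-\mu_{k-1}.
\end{equation}
Indeed, adding these inequalities shows that the flow costs at least $\mu_h-g(0,0)$.

We have $\varepsilon_{k+1}(b)-\delta_k(b)=\max\{\alpha_k(b),\beta_k(b-1)\}$. The difference of the two arguments is $g(b,k)-g(b-1,k)$, which is nondecreasing in $b$. So there is $t\in\{1,\dots,l\}$ such that the maximum at $b_j$ equals
$$\beta_k(b_j-1)\le\varepsilon_k(a_{j-1})\ \text{ for }2\le j\le t,\qquad \alpha_k(b_j)\le\varepsilon_k(a_j)\ \text{ for }j>t.$$
This uses every $a_j$ except $a_t$. Let $c$ attain $\mu_{k-1}$. If $a_t>c$, then $\varepsilon_k(a_t)\ge\alpha_k(c+1)\ge\mu_k-\mu_{k-1}$. If $a_t\le c$, then $\varepsilon_k(a_t)\ge\beta_k(c)\ge\mu_k-\mu_{k-1}$. This proves (\ref{row}).
\end{proof}

The {\em master problem} on a basic piece is to minimize $\sum_T f_T(x|_T)$ over the points $x$ of the piece. Here $T$ runs through a given set of frames that includes all single vectors. Each $f_T$ is a convex table that is infinite unless all coordinates lie in $[-R,R]$. The number $R$ and the finite values are given in unary.

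We need two results of discrete convex analysis \cite[Chapters 6 and 8]{Mur}. First, an infimal convolution of M-convex functions is M-convex if it never takes the value $-\infty$. Second, if $f$ is integer valued and L-convex, then its conjugate $f^*(\sigma)=\sup_\pi(\sigma\pi-f(\pi))$ is M-convex and $f^{**}=f$, all suprema being over integer vectors.

These apply to our tables. For rank $2$, condition (\ref{convex}) implies the exchange axiom that defines M-convexity. For finite functions the converse holds too: the axiom gives (\ref{convex}) for $\{0,\pm1\}$-valued $u,v$, and the general case follows by summation. Now write a state as the differences of potentials $\pi$ on a triangle or an edge. Applying (\ref{convex}) to $\max(\pi'-\pi,0)$ and $\min(\pi'-\pi,0)$ shows that $f$ is submodular in $\pi$. It is also invariant under adding a constant to $\pi$, so it is L-convex.

\begin{lemma}\label{master}
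The master problem can be solved in NC with one call for a minimum weight bipartite perfect matching with unary weights.
\end{lemma}
\begin{proof}
For rank at most $11$, enumerate the values of $x$ on a basis. Otherwise take $G$ from Lemma~\ref{basic}. We may assume that each table has a finite value. Let $C$ be the sum, over the tables, of the largest finite absolute value. Put $K=2C+1$ and
$$\hat f_T(z)=\min_{z'}\big(f_T(z')+K\|z-z'\|_1\big).$$
This function is finite and convex, and it equals $f_T$ wherever $f_T$ is finite. Replace each $f_T$ by any function between $\hat f_T$ and $f_T$. Points of finite cost keep their cost, which is at most $C$, and all other points cost more than $C$. So it suffices to solve such a modified problem.

In case (b) we use $\hat f_T$ and $\rho=R$. Replace each edge by $2R$ parallel arcs, adding supply $R$ at its tail and demand $R$ at its head. Split each node that carries a frame into three nodes $v_1,v_2,v_3$, one on each edge. Attach the network of Lemma~\ref{gadget} to them and add demand $R$ at each. The master problem has become a minimum cost flow problem.

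In case (a), view $f_T$ as a function of the potentials on its two or three nodes. Then $f_T^*$ is finite and convex on the integer vectors $\sigma$ with sum zero. Attach to these nodes the network for $f_T^*$ with $\rho=2K$, shifting the demands so that it delivers net amounts $\sigma$. The resulting network has a feasible flow, with all $\sigma$ zero. Relax flow conservation at the nodes of $G$ with multipliers $\pi$. Up to a constant, the Lagrangian dual function is $-\sum_T\tilde f_T(\pi)$, where
$$\tilde f_T(\pi)=\max\{\sigma\pi-f_T^*(\sigma):\ \sigma_v\ge-2K\text{ for all }v\}.$$
Clearly $\tilde f_T\le f_T$. By the conjugacy theorem, $\hat f_T(\pi)=\sigma\pi-\hat f_T^*(\sigma)$ for some integer $\sigma$. This $\sigma$ is a subgradient of $\hat f_T$. A unit change of one potential changes $\hat f_T$ by at most $2K$, so $\|\sigma\|_\infty\le2K$. As $f_T^*\le\hat f_T^*$, we get $\tilde f_T\ge\hat f_T$. So integer optimal multipliers solve the master problem. They are obtained from a minimum cost flow by a shortest path computation in its residual network.

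In both cases it remains to find a minimum cost $0/1$ flow. Assign each arc to its head if it is used and to its tail otherwise. Conservation prescribes how many arcs each node receives. Taking that many copies of each node gives a bipartite perfect matching problem with unary weights.
\end{proof}

\subsection{Evaluating the tree---Proof of Theorem~\ref{main}}\label{sec:eval}
Let $A$ have $n$ columns, and let $E$ consist of its nonzero rows and the unit vectors. Zero rows are checked directly. The points of $E$ are the vectors $x\in\Z^n$. Compute the tree of Lemma~\ref{tree}. The union of its pieces is a system containing the unit vectors, so all its vectors have entries in $\{0,\pm1\}$.

By total unimodularity, every minimal face of $\{x:Ax\le b\}$ contains an integer vector with $\|x\|_\infty\le n\|b\|_\infty$. So with $R=n^2\|b\|_\infty+1$ we may require $|x(a)|\le R$ for all vectors $a$ of all pieces. This preserves feasibility, and it preserves the optimum if that is finite. Assign each inequality of $Ax\le b$ and each term $c_jx_j$ to one piece containing its vector. Every vector of every piece now carries a convex function $\varphi_a$.

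The {\em servant} of a piece $P$ is the subtree formed by $P$ and its descendants. Its table $f_P(z)$ is the minimum cost in that subtree when the root of $P$ has state $z$. By Lemma~\ref{table} it is convex, and it has $O(R^2)$ finite entries.

The tree may be deep, so we do not compute these tables level by level. For each piece with children, call one child with a largest subtree {\em heavy}. The edges to heavy children partition the tree into paths. A downward walk meets only logarithmically many of these paths, because the subtree size at least halves at each other edge. We treat a path as soon as all paths hanging from it are finished.

Let $P$ be a piece on the path. Let $z$ be a state of its root and $z'$ a state of the root of its heavy child; for a leaf, use the empty frame. Define $M_P(z,z')$ as the minimum, over the points of $P$ with these two states, of the costs in $P$ plus the tables of the other children. Fixing a state amounts to adding a convex table with one finite entry, and tables on the same frame can be added. So this is a master problem, and all its finite values are bounded by $R\|c\|_1$.

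By Lemma~\ref{master}, all entries of all matrices $M_P$ on the path are found in one round of matching calls. The table of the first piece on the path is the $(\min,+)$-product of these matrices, which we compute by a balanced binary tree of multiplications. After logarithmically many rounds we know the optimum. Retracing the minimizers from the top gives optimal points of the pieces that agree on the frames, and hence an optimal $x$.

Finally, a feasible program is unbounded exactly when $\min\{cx:Ax\le0,\ -1\le x\le1\}$ is negative. This is a bounded program of the same kind. \qed

\section{Regular matroid polytopes}
By Edmonds' theorem \cite{Edm}, the independence polytope is given by $x\ge0$ and $x(F)\le r(F)$ for all flats $F$. By Yannakakis' theorem \cite{Yan}, it therefore suffices to show that the matrix $r(F)-|I\cap F|$, indexed by flats $F$ and independent sets $I$, has {\em nonnegative rank} $O(rn)$. That is, we must write it as a sum of $O(rn)$ nonnegative matrices of rank one.

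The construction in \cite{AF} copies the whole formulation of a servant for each state of its root, and these copies account for the exponent $6$. We copy only the piece at the root.

\subsection{Basic pieces}
Let $P$ be a basic system with $d$ designated frames. A {\em packing} is a family $\cS$ of subspaces whose sum is direct, each spanned by one vector of $P$ or by a designated frame. For a subspace $F$ spanned by vectors of $P$, put
$$\Delta(F,\cS)=\dim F-\sum_{S\in\cS}\dim(F\cap S).$$
The next lemma extends Martin's formulation \cite{Mar}. It plays the role of the formulations for graphic and cographic parts in \cite{AF}.

\begin{lemma}\label{local}
The matrix $\Delta$ has nonnegative rank $O\big(1+r(P)(|P|+d)\big)$.
\end{lemma}
\begin{proof}
For rank at most $11$ there are boundedly many subspaces $F$. Otherwise take $G$ from Lemma~\ref{basic}. Extend each packing by single vectors until it spans $\spn P$. This lowers $\Delta$ by the number of added vectors that lie in $F$, a matrix of nonnegative rank at most $|P|$. So we may assume that $\cS$ spans.

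In case (a), view the members of $\cS$ as sets of two or three nodes. They form a spanning hypertree. The edges in $F$ partition the nodes into components $U$, and
$$\Delta(F,\cS)=\sum_U\Big(|U|-1-\sum_{S\in\cS}\max\{|S\cap U|-1,0\}\Big).$$
Choose a node $u$ in each $U$, depending only on $F$. Seen from $u$, every $S\in\cS$ has a nearest node $t$, and every node other than $u$ lies in $S-t$ for exactly one $S$. So the term of $U$ counts the sets $S$ that meet $U$ and have $t\notin U$. Thus $\Delta$ counts the triples $(u,S,t)$ that satisfy one condition on $F$ and one condition on $\cS$. There are $O(r(P)(|P|+d))$ possible triples.

In case (b), the planes in $\cS$ correspond to a stable set $Z$ of nodes of degree $3$. The edges that lie in no member of $\cS$ form a spanning tree $H$ of $G-Z$. Write $F$ also for the set of edges in $F$. Suppose $G-F$ has $c$ components, $i$ of which are single nodes of $Z$. Then $\dim F=|F|-c+1$. A node of $Z$ meets $0$, $1$, or $3$ edges of $F$, and its plane then meets $F$ in dimension $0$, $1$, or $2$. Hence
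$$\Delta(F,\cS)=|F\cap H|+1-(c-i).$$
This is the sum, over the components $U$ of $G-F$ that meet $H$, of the number of components of $H-F$ in $U$ minus one.

Single nodes $U$ contribute nothing. In every other $U$ choose an edge $e$, depending only on $F$. Orient $H$ towards an end of $e$ outside $Z$. The term of $U$ counts the arcs of $H$ that lie in $F$ and have their tail in $U$. So $\Delta$ counts pairs of an edge $e$ and an arc that satisfy one condition on $F$ and one on $\cS$. There are $2|P|^2$ possible pairs, and $|P|\le3r(P)$ because $G$ has minimum degree at least $3$.
\end{proof}

\subsection{Composing across frames---Proof of Theorem~\ref{compact}}
Delete the loops and represent the matroid by a system, with parallel elements sharing a vector. As long as some piece is not basic, split it along a separation of minimum order, using Lemma~\ref{frame}. A piece of rank $s\ge12$ yields ranks $s_1,s_2<s$ with $s_1+s_2\le s+2$. By induction we end with at most $\max\{1,r-2\}$ pieces $P_i$. Each split adds at most six vectors, so $\sum|P_i|\le n+6r$. In each piece designate the frames on its incident edges. Assign each element to one piece containing its vector.

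Let $F$ be the span of a flat and let $I$ be independent. For each piece $P_i$ define:
\begin{itemize}
\item $W_i$, the span of its root;
\item $F_i=\spn{F\cap P_i}$ and $R_i=F\cap W_i$;
\item $I_i$, the part of $I$ assigned to $P_i$;
\item $S_i$, the intersection of $W_i$ with the span of the part of $I$ assigned to the servant of $P_i$.
\end{itemize}
By Fact~\ref{trace}, $R_i$ and $S_i$ are spanned by subsets of the root. So each takes at most five values. Adding the pieces one by one gives $\dim F=\sum_i(\dim F_i-\dim R_i)$.

Choose a complement $C_i$ of $R_i\cap S_i$ in $R_i$ that is spanned by vectors of the root and depends only on $(R_i,S_i)$. Let $\cS_i$ consist of the lines spanned by the elements of $I_i$, the spaces $S_j$ of the children of $P_i$, and $C_i$, with zero spaces omitted. This is a packing. Indeed, the members other than $C_i$ lie in the spans of disjoint parts of $I$, and their sum meets $W_i$ within $S_i$. We have
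\begin{align*}
\Delta(F_i,\cS_i)={}&\dim F_i-\dim R_i-|I_i\cap F|\\
&+\dim(R_i\cap S_i)-\sum_{j\text{ child of }i}\dim(R_j\cap S_j).
\end{align*}
The terms on the second line cancel in the sum over all pieces. So
$$\dim F-|I\cap F|=\sum_i\Delta(F_i,\cS_i).$$

Fix one of the at most $25$ values of $(R_i,S_i)$. This is one condition on $F$ and one on $I$. Under it, $F_i$ depends only on $F$ and $\cS_i$ depends only on $I$. So Lemma~\ref{local} bounds the nonnegative rank of the $i$th term by $O(r(|P_i|+d_i+1))$, where $d_i$ is the degree of $P_i$ in the tree. These bounds add up to $O(rn)$. \qed

\end{document}
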